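\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bs}{\mathbb S}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\cl}{\mathcal L}
\newcommand{\fz}{\mathfrak Z}
\newcommand{\si}{\Sigma^\infty}
\newcommand{\sip}{\Sigma^\infty_+}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Barc}{Bar}
\DeclareMathOperator*{\holim}{holim}

\title{What the string topology spectrum knows about a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, simply connected manifold. The ring spectrum $LM^{-TM}$ of Cohen and Jones depends only on the homotopy type of $M$. We determine how much of the homotopy type it retains. Two such manifolds have equivalent string topology spectra if and only if the spherical group rings of their loop spaces are equivalent. Thus the loop product alone determines the stable homotopy type of $M$, the circle action on $\sip LM$, and the Waldhausen $K$-theory of $M$. In the metastable range it determines the homotopy type away from the prime $2$. In general it does not determine the homotopy type at any prime, and it does not see the Kervaire invariant. We prove a similar reconstruction theorem for the $E_k$ ring spectrum $\Map(S^k,M)^{-TM}$. This spectrum distinguishes the Kervaire manifold from $S^n\times S^n$ exactly when $k$ exceeds the number of independent vector fields on $S^n$.
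\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a closed manifold of dimension $d$, with free loop space $LM$. In \cite{CJ} Cohen and Jones lifted the loop product of Chas and Sullivan \cite{CS} to a multiplication on the Thom spectrum $LM^{-TM}$, and compared it with the cup product in Hochschild cohomology. Their construction uses tubular neighborhoods, but its result is a homotopy invariant \cite{CKS,Klein}. This paper concerns the converse question: what can be recovered from the ring spectrum? For simply connected manifolds we give an exact answer, and we show that it is strictly less than the homotopy type.

We treat maps from spheres of all dimensions together. Let $\bs$ be the sphere spectrum, and let $DX=F(\sip X,\bs)$ be the commutative ring spectrum dual to a space $X$. For $k\geq1$ put
$$
\cl_k(M)=\holim_{x\in M}\ \sip\Omega^k_xM .
$$
This is the spectrum of sections of a bundle of $E_k$ rings, so it is an $E_k$ ring. For smooth $M$, Atiyah duality identifies $DM$ with $M^{-TM}$ and $\cl_k(M)$ with $\Map(S^k,M)^{-TM}$, and $\cl_1(M)$ is the ring spectrum of Cohen and Jones \cite{Klein,CJ2}. The definition also makes sense for topological manifolds, which we allow unless smoothness is mentioned. If $M$ is $k$-connected, then $\cl_k(M)$ is the center of the $E_k$ ring $DM$ (proposition \ref{center}), and this gives it an $E_{k+1}$ structure.

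Our first theorem recovers the ring from its center.

\begin{theorem}\label{recon}
Let $M$ and $N$ be closed, $k$-connected manifolds, with $k\geq 1$. The following are equivalent.
\begin{enumerate}
\item $\cl_k(M)$ and $\cl_k(N)$ are equivalent as $E_k$ rings.
\item $DM$ and $DN$ are equivalent as $E_k$ rings.
\item $\cl_k(M)$ and $\cl_k(N)$ are equivalent as $E_{k+1}$ rings.
\end{enumerate}
When $k=1$ these are also equivalent to:
\begin{enumerate}\setcounter{enumi}{3}
\item $\sip\Omega M$ and $\sip\Omega N$ are equivalent as $A_\infty$ rings.
\end{enumerate}
\end{theorem}

No compatibility with evaluation maps or constant loops is assumed in (1). So for simply connected $M$, the abstract $A_\infty$ ring $LM^{-TM}$ determines the stable homotopy type of $M$ and its cohomology ring. It also determines every invariant of the ring $R=\sip\Omega M$. Among these are the category of parametrized spectra over $M$, the spectrum $\sip LM=THH(R)$ with its circle action, and $A(M)=K(R)$.

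In the metastable range the answer can be made explicit.

\begin{theorem}\label{meta}
Let $M$ and $N$ be closed, $(r-1)$-connected manifolds of dimension at most $3r-2$, with $r\geq2$.
\begin{enumerate}
\item The $A_\infty$ rings $\cl_1(M)$ and $\cl_1(N)$ are equivalent if and only if there is an equivalence $\si M\to\si N$ that commutes up to homotopy with the reduced diagonals.
\item If they are equivalent, then $M$ and $N$ are homotopy equivalent after inverting $2$.
\item Suppose that $M$ and $N$ have dimension $2r$. For $r$ even, the rings are equivalent if and only if $M\simeq N$. For $r$ odd, they are equivalent if and only if some homotopy equivalence of the $r$-skeleta matches the attaching maps of the top cells, up to sign and modulo Whitehead squares.
\end{enumerate}
\end{theorem}

The Whitehead squares in (3) carry the Kervaire invariant, and we next find exactly when higher string topology detects them. For $n$ odd let $K^{2n}$ be the Kervaire manifold \cite{Kervaire,Wall}. Its homotopy type is
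$$
K^{2n}\simeq (S^n\vee S^n)\cup_{[\iota_1,\iota_2]+[\iota_1,\iota_1]+[\iota_2,\iota_2]}e^{2n}.
$$
Let $V_m$ be the unit tangent bundle of $S^m$, that is, the Stiefel manifold of $2$-frames in $\br^{m+1}$.

\begin{theorem}\label{fields}
\begin{enumerate}
\item Let $n\geq3$ be odd and $1\leq k\leq n-1$. The $E_k$ rings $\cl_k(K^{2n})$ and $\cl_k(S^n\times S^n)$ are equivalent if and only if $S^n$ has $k$ linearly independent vector fields.
\item Let $m\geq3$ and $1\leq k\leq m-2$. The $E_k$ rings $\cl_k(V_m)$ and $\cl_k(S^m\times S^{m-1})$ are equivalent if and only if $S^m$ has $k+1$ linearly independent vector fields.
\end{enumerate}
\end{theorem}

Taking $k$ as large as allowed, one recovers the classical fact that the two manifolds in each pair are homotopy equivalent only when $n$, or $m$, is $3$ or $7$. Since spheres can have arbitrarily many vector fields, no fixed $k$ makes $\cl_k$ a complete homotopy invariant of smooth, $k$-connected manifolds. In the other direction, when $m\equiv1 \pmod 4$ the ring spectrum of Cohen and Jones distinguishes $V_m$ from $S^m\times S^{m-1}$, although these have the same stable homotopy type and the same cohomology ring.

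Our last theorem shows that adding the circle action in homology does not help, and that information is lost at every prime. Recall that $K^{2n}$ is smoothable in dimensions $30$, $62$ and $126$; see \cite{HHR,LWX} and the references there.

\begin{theorem}\label{fakes}
\begin{enumerate}
\item Let $(M,N)$ be either $(K^{2n},S^n\times S^n)$ with $2n=30,62$ or $126$, or $(V_m,S^m\times S^{m-1})$ with $m\equiv3\pmod4$ and $m\geq11$. Then $M$ and $N$ are not homotopy equivalent, but $LM^{-TM}\simeq LN^{-TN}$ as $E_2$ rings. Moreover there is a stable equivalence $\sip LM\simeq\sip LN$, compatible with the circle actions, which for suitable orientations induces isomorphisms of the Chas--Sullivan Batalin--Vilkovisky algebras and string Lie algebras.
\item For every odd prime $p$ there is a closed, smooth, $2$-connected manifold $M$ of dimension $4p-2$ such that $\cl_1(M)\simeq\cl_1(S^3\times S^{4p-5})$ as $E_2$ rings, while $M$ is not $p$-locally equivalent to $S^3\times S^{4p-5}$.
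\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks. 1.} Mandell proved that the $E_\infty$ algebra of integral cochains determines a simply connected finite complex \cite{Mandell}. Rationally the associative structure is enough, by a theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW}. The examples above are therefore torsion phenomena. For highly connected manifolds, related coincidences are known for based loop spaces \cite{BT} and for loop homology over a field \cite{BB}.

\noindent\textbf{2.} Three of our tools are not new. Proposition \ref{center} is a form of theorem 3 of \cite{CJ} (see \cite{Moriya} for a corrected proof) and of its higher analogues \cite{Hu,GTZ}. The fact that the $E_k$ ring dual to a $k$-fold suspension is a stable invariant appears in the work of Heuts and Land \cite{HL}. The use of twisted Euler classes to detect vector fields follows Crabb \cite{Crabb}.

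\noindent\textbf{3.} We prove nothing about manifolds that are not simply connected. We also do not decide whether the loop coproduct, or a chain level refinement of the Batalin--Vilkovisky structure, separates the manifolds of theorem \ref{fakes}. The $E_{k+1}$ structure is always that of the center.

\medskip
Section 1 identifies $\cl_k(M)$ with a center and proves theorem \ref{recon}. Section 2 treats the metastable range. In section 3 we give two ways of changing a space without changing the $E_k$ ring $DX$, and an obstruction showing when they must fail. These prove theorem \ref{fields}. Theorem \ref{fakes} is proved in section 4.

\section{The center of $DM$: the proof of theorem \ref{recon}}

In this section we first show that $\cl_k(M)$ is determined by $DM$, and then reverse the construction. We work in $\infty$-categories, and use the following facts from \cite[\S\S5.2--5.3]{HA}.

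A map $f:A\to B$ of $E_k$ rings has a \emph{centralizer} $\fz(f)$. This is the $E_k$ ring characterized by
\begin{equation}\label{cent}
\Map_{E_k}(C,\fz(f))\simeq \Map_{E_k}(C\wedge A,B)\times_{\Map_{E_k}(A,B)}\{f\}.
\end{equation}
The \emph{center} $\fz(\mathrm{id}_A)$ is an $E_{k+1}$ ring. The centralizer of an augmentation $A\to\bs$ is the \emph{Koszul dual} $A^!$. It is the dual of the $E_k$ coalgebra $\Barc^kA$, and there is a natural biduality map $A\to A^{!!}$. Finally, $\Omega^k$ is an equivalence from pointed $k$-connected spaces to connected $E_k$ spaces, with inverse $\Barc^k$.

\begin{lemma}\label{koszul}
Let $Z$ be a pointed, $k$-connected space. There is a natural equivalence of augmented $E_k$ rings $(\sip\Omega^kZ)^!\simeq DZ$. If $Z$ is a finite complex, the biduality map $\sip\Omega^kZ\to(DZ)^!$ is an equivalence.
\end{lemma}

\begin{proof}
The functor $\sip$ is symmetric monoidal and preserves colimits. Hence $\Barc^k(\sip\Omega^kZ)\simeq\sip Z$, with coalgebra structure given by the diagonal. This proves the first statement.

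The spectrum $\Barc^k(DZ)$ is the realization of a $k$-fold simplicial spectrum with terms $(DZ)^{\wedge j_1\cdots j_k}$. If $Z$ is finite, its dual is the totalization of the spectra $\sip Z^{j_1\cdots j_k}$. The biduality map is then the canonical map
$$
\sip\Omega^kZ=\sip\mathrm{Tot}\,Z^{j_1\cdots j_k}\longrightarrow \mathrm{Tot}\,\sip Z^{j_1\cdots j_k}.
$$
For a simply connected space $Y$, the map $\sip\Omega Y\to\mathrm{Tot}\,\sip Y^{\bullet}$ is an equivalence, by the convergence of the Eilenberg--Moore spectral sequence. Applying this to $Y=Z^{j_2\cdots j_k}$ totalizes the first index and replaces $Z$ by $\Omega Z$. Since $Z$ is $k$-connected, we may do this $k$ times.
\end{proof}

\begin{proposition}\label{center}
If $M$ is a $k$-connected finite complex, then $\cl_k(M)$ is equivalent, as an $E_k$ ring, to the center of the $E_k$ ring $DM$.
\end{proposition}

\begin{proof}
Each $x\in M$ gives an augmentation $x^*:DM\to\bs$, and $DM$ is the limit of this diagram of $E_k$ rings under $DM$. By (\ref{cent}), centralizers commute with limits in the target. So lemma \ref{koszul} gives
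$$
\fz(\mathrm{id}_{DM})\simeq\holim_{x\in M}\fz(x^*)\simeq\holim_{x\in M}\sip\Omega_x^kM. \qedhere
$$
\end{proof}

The units and augmentations of the rings $\sip\Omega^k_xM$ give maps of $E_k$ rings
$$
DM\xrightarrow{\ \sigma_M\ }\cl_k(M)\xrightarrow{\ ev_M\ }DM,\qquad ev_M\circ\sigma_M=\mathrm{id}.
$$
An equivalence $\cl_k(M)\to\cl_k(N)$ need not respect these maps. The next lemma shows that this does not matter.

\begin{lemma}\label{degree}
Let $M$ and $N$ be closed and $k$-connected. If $\psi:\cl_k(M)\to\cl_k(N)$ is an equivalence of ring spectra, then $f=ev_N\circ\psi\circ\sigma_M:DM\to DN$ is an equivalence.
\end{lemma}

\begin{proof}
There is a spectral sequence
$$
H^i(M;H_j(\Omega^kM))\Longrightarrow H_{j-i}(\cl_k(M)).
$$
Since $\Omega^kM$ is connected, the lowest nonzero homology group of $\cl_k(M)$ is $H^d(M;\bz)\cong\bz$, in degree $-d$. Both $\sigma_M$ and $ev_M$ are isomorphisms in this degree. It follows that $N$ also has dimension $d$, and that $f$ induces an isomorphism $H^d(M;\bz)\to H^d(N;\bz)$.

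Let $\mathbb F$ be a field. Then $f$ induces a ring homomorphism $H^*(M;\mathbb F)\to H^*(N;\mathbb F)$ which is injective in degree $d$. By Poincar\'e duality every nonzero ideal of $H^*(M;\mathbb F)$ contains the top class, so this homomorphism is injective. The same argument applied to $\psi^{-1}$ gives an injection in the other direction. The two algebras therefore have the same dimension, and $f$ is an isomorphism on homology with coefficients in every field. As $DM$ and $DN$ are finite spectra, $f$ is an equivalence.
\end{proof}

\begin{proof}[Proof of theorem \ref{recon}]
If $\psi$ is an $E_k$ map then so is $f$, so (1) implies (2). Proposition \ref{center} shows that (2) implies (3), and (3) implies (1).

Now let $k=1$. The Koszul dual of an augmented ring $A$ is then the endomorphism ring of the $A$-module $\bs$, up to passing to the opposite ring. All the rings below are equivalent to their opposites.

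Assume (2). We obtain two $DM$-modules $\bs'$ and $\bs''$ with underlying spectrum $\bs$, from base points of $M$ and of $N$. By lemma \ref{koszul} their endomorphism rings are $\sip\Omega M$ and $\sip\Omega N$, so it suffices to show that the modules are equivalent. The bar resolution expresses $F_{DM}(\bs',\bs'')$ as the limit of a tower with layers $\Sigma^{-s}(\si M)^{\wedge s}$, $s\geq0$. The $s$th layer is $(s-1)$-connected, because $M$ is simply connected. Hence the forgetful map $F_{DM}(\bs',\bs'')\to\bs$ is onto on $\pi_0$. A lift of $1$ is an equivalence of modules. This proves (4).

Assume (4). Modules over $\sip\Omega M$ are parametrized spectra over $M$. The trivial $\sip\Omega N$-module $\bs$ has endomorphism ring $DN$. It corresponds to a parametrized spectrum over $M$ with fiber $\bs$. Such a spectrum is invertible under the fiberwise smash product, so its endomorphism ring is $DM$. This proves (2).
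\end{proof}

\section{The metastable range: the proof of theorem \ref{meta}}

In this section $M$ and $N$ are as in theorem \ref{meta}, with chosen base points, and $\Delta$ denotes the reduced diagonal. The idea is that in this range there is no room for operations with three or more inputs.

\begin{proof}[Proof of part (1)]
Suppose that the rings are equivalent. Dualizing the equivalence of theorem \ref{recon}(2) gives an equivalence $\sip M\to\sip N$ that commutes with diagonals and counits. The counit is an isomorphism on $\pi_0$, so the equivalence also preserves the classes of the base points. It therefore induces an equivalence $\phi:\si M\to\si N$ with $(\phi\wedge\phi)\Delta\simeq\Delta\phi$.

Conversely, suppose that $\phi$ is given. Its dual is a homotopy multiplicative equivalence between the augmentation ideals of $DN$ and $DM$, which are nonunital $A_\infty$ rings. The obstruction to extending an $A_{j-1}$ map between them to an $A_j$ map lies in
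$$
[\Sigma^{j-2}\si M,\ \si N^{\wedge j}].
$$
The source has dimension at most $3r+j-4$ and the target is $(jr-1)$-connected, so this group is zero for all $j\geq3$. We obtain an $A_\infty$ equivalence of the ideals. Now adjoin units and apply theorem \ref{recon}.
\end{proof}

\begin{proof}[Proof of part (2)]
Localize all spaces and spectra away from $2$. Write $Q=\Omega^\infty\Sigma^\infty$, and let $\epsilon:\si QN\to\si N$ be the counit. Consider
$$
\delta=(\epsilon\wedge\epsilon)\Delta-\Delta\epsilon:\ \si QN\longrightarrow\si N\wedge N.
$$
Composing with the projection to the extended square $D_2N=(N\wedge N)_{hC_2}$ and taking adjoints gives a map $h:QN\to QD_2N$. Let $Y$ be its fiber. If $\hat\phi:M\to QN$ is adjoint to the map $\phi$ of part (1), then
$$
\delta\circ\si\hat\phi=(\phi\wedge\phi)\Delta-\Delta\phi=0.
$$
So $\hat\phi$ lifts to $Y$. For the same reason, so does the inclusion $N\to QN$.

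We claim that $N\to Y$ is $(3r-2)$-connected. Take homology with coefficients in a field of characteristic different from $2$. In degrees less than $3r$ we have $\tilde H_*(QN)=\tilde H_*(N)\oplus\mathrm{Sym}^2\tilde H_*(N)$, where the second summand is spanned by Pontrjagin products $ab$. The map $\epsilon_*$ kills these products, so $\delta_*(ab)=a\otimes b+(-1)^{|a||b|}b\otimes a$. Thus $h$ induces an isomorphism
$$
H_i(QN,N)\longrightarrow\tilde H_i(QD_2N),\qquad i<3r.
$$
The space $Y$ is $(r-1)$-connected and $QD_2N$ is $(2r-1)$-connected. By the Serre spectral sequence, $H_i(QN,Y)\to\tilde H_i(QD_2N)$ is an isomorphism in the same range. Hence $H_i(Y,N)=0$ for $i\leq3r-2$. The spaces are simply connected and of finite type over $\bz[1/2]$, so the claim follows.

Since $\dim M\leq3r-2$, the map $\hat\phi$ lifts to a map $M\to N$. This stabilizes to $\phi$, so it is an equivalence.
\end{proof}

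\begin{proof}[Proof of part (3)]
Write $M\simeq W\cup_\alpha e^{2r}$ and $N\simeq W'\cup_{\alpha'}e^{2r}$, where $W$ and $W'$ are wedges of $r$-spheres. Maps $\si M\to\si N\wedge N$ are detected in homology, for dimensional reasons. So the condition in part (1) says that there is a stable equivalence inducing an isomorphism of cohomology rings. Equivalently, one can identify $W$ with $W'$, and change the sign of $\alpha'$ if necessary, so that $\alpha$ and $\alpha'$ have the same stabilization and give the same cup product form.

The group $\pi_{2r-1}(W)$ is the sum of one copy of $\pi_{2r-1}(S^r)$ for each sphere, and of infinite cyclic groups generated by $[\iota_i,\iota_j]$, $i<j$. The cup product form records the Hopf invariants of the components of the first kind, and the coefficients of those of the second kind \cite{Wall}. The kernel of $\pi_{2r-1}(S^r)\to\pi^s_{r-1}$ is generated by $[\iota,\iota]$. This class has Hopf invariant $\pm2$ for $r$ even, and $0$ for $r$ odd. So the condition says that $\alpha=\alpha'$ when $r$ is even, and that $\alpha-\alpha'$ is a sum of Whitehead squares when $r$ is odd.
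\end{proof}

\section{Extended squares, vector fields, and a proof of theorem \ref{fields}}

By theorem \ref{recon}, we must decide when the $E_k$ rings dual to the manifolds in theorem \ref{fields} are equivalent. We begin with the constructions, and then turn to the obstruction.

Let $Y$ be a connected pointed space. By May's theorem \cite{May}, $\Omega^k\Sigma^kY$ is the free $E_k$ space on $Y$. So $E_k$ maps from $\sip\Omega^k\Sigma^kY$ to a ring $C$ are pointed maps $Y\to(\Omega^\infty C,1)$. Subtracting $1$ identifies these with maps of spectra $\si Y\to C$. Thus there is a natural equivalence of augmented $E_k$ rings
\begin{equation}\label{free}
\sip\Omega^k\Sigma^kY\simeq \mathrm{Free}_{E_k}(\si Y).
\end{equation}

\begin{proposition}\label{change}
\begin{enumerate}
\item Let $W$ be a pointed, $k$-connected space, and let $\alpha,\alpha'\in\pi_j(W)$ with $j>k$. Suppose that their adjoints have the same image in $\pi_{j-k}(\si\Omega^kW)$. Then $D(W\cup_\alpha e^{j+1})$ and $D(W\cup_{\alpha'}e^{j+1})$ are equivalent as augmented $E_k$ rings.
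\item Let $\xi$ be a stably trivial vector bundle of rank $a\geq1$ over a connected complex $B$. Then $DS(\xi\oplus\br^{k+1})$ and $D(B\times S^{a+k})$ are equivalent as augmented $E_k$ rings under $DB$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Connected $E_k$ spaces are closed under pushouts in all $E_k$ spaces, and $\sip$ preserves colimits of $E_k$ algebras. By (\ref{free}) we therefore have a pushout square of augmented $E_k$ rings
$$
\begin{CD}
\mathrm{Free}_{E_k}(\bs^{j-k}) @>>> \sip\Omega^kW\\
@VVV @VVV\\
\bs @>>> \sip\Omega^k(W\cup_\alpha e^{j+1}).
\end{CD}
$$
The top map is classified by the image of $\alpha$ in $\pi_{j-k}(\si\Omega^kW)$. So $\alpha$ and $\alpha'$ give equivalent pushouts. Now take Koszul duals and use lemma \ref{koszul}.

(2) By (\ref{free}) and lemma \ref{koszul}, $D(\Sigma^kY)\simeq\mathrm{Free}_{E_k}(\si Y)^!$, naturally in $Y$. The fiber of $S(\xi\oplus\br^{k+1})$ over $b\in B$ is $\Sigma^kS^{\xi_b}$, so
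$$
DS(\xi\oplus\br^{k+1})\simeq\holim_{b\in B}\ \mathrm{Free}_{E_k}(\si S^{\xi_b})^!.
$$
A stable trivialization of $\xi$ identifies this diagram of augmented $E_k$ rings with a constant diagram. The limit of the units is the map from $DB$. The augmentation is obtained by evaluating at a point of $B$.
\end{proof}

Let $A$ be an $E_k$ ring and $x:\bs^{-a}\to A$ a homotopy class. The space of binary operations in the little $k$-disks operad is equivalent to $S^{k-1}$ with its antipodal action. So $x$ has an \emph{extended square}
$$
P_k(x):(S^{k-1}_+\wedge\bs^{-a}\wedge\bs^{-a})_{hC_2}\longrightarrow A,
$$
which is preserved by $E_k$ maps. If $A=DX$, then $x$ is a stable cohomotopy class of $X$, and $P_k(x)$ is adjoint to the equivariant map
\begin{equation}\label{square}
S^{k-1}_+\wedge\sip X\longrightarrow\sip X\wedge\sip X\xrightarrow{\ x\wedge x\ }\bs^a\wedge\bs^a
\end{equation}
given by the diagonal. We use the same notation for reduced classes on a pointed space.

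For a vector bundle $E$, let $\gamma(E):\bs\to\si S^E$ be the fiberwise zero section, or stable cohomotopy Euler class. In view of the cofiber sequence $S(E)_+\to S^0\to S^E$, a null homotopy of $\gamma(E)$ is the same as a \emph{stable section} of $S(E)$. By this we mean a fiberwise section of $\sip S(E)\to\bs$.

Let $H$ be the canonical line bundle over real projective space. Equivariant maps over $S^{k-1}$ are the same as fiberwise maps over $\rp^{k-1}$. In these terms the diagonal of a representation sphere $S^E$ is
\begin{equation}\label{diag}
\mathrm{id}\wedge\gamma(E\otimes H):\ S^E\longrightarrow S^E\wedge S^{E\otimes H}.
\end{equation}
For $k\leq a$ the bundle $aH$ over $\rp^{k-1}$ has a nowhere zero section. Therefore
\begin{equation}\label{proj}
P_k(x)=0\quad\text{for the projection }x:Y\times S^a\to S^a,\quad k\leq a.
\end{equation}

We shall use Adams' theorem in the following form \cite{Adams}, \cite[Example 6.3]{AdamsJ}. If $(m+1)H$ is stably fiber homotopically trivial over $\rp^l$, then $S^m$ has $l$ linearly independent vector fields.

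\begin{lemma}\label{adams}
Suppose that $TS^m\cong F\oplus\br^j$, where $j\geq0$ and $F$ has rank $a$. Let $U:\si(S^m)^F\to\bs^a$ be a Thom class, that is, a map of degree $\pm1$ on each fiber. If $P_k(U)=0$, then $S^m$ has $k+j$ linearly independent vector fields.
\end{lemma}

\begin{proof}
Regard $U$ as a fiberwise equivalence $\si S^F\to\bs^a$. By (\ref{square}) and (\ref{diag}), $P_k(U)$ is the composite of $\mathrm{id}\wedge\gamma(F\otimes H)$ with the fiberwise equivalence $U\wedge U$. Since $\si S^F$ is invertible, it follows that $\gamma(F\otimes H)$ is null over $S^m\times\rp^{k-1}$.

For $b\in S^m$ we have $\br^{m+1}=F_b\oplus\br^j\oplus\br b$. So over $S^m\times\rp^{k+j}$,
$$
(m+1)H\cong (F\otimes H)\oplus(j+1)H,
$$
and $\gamma((m+1)H)=\gamma(F\otimes H)\wedge\gamma((j+1)H)$. The first factor is null over a tubular neighborhood $Z$ of $\rp^{k-1}$, which we choose to miss the point $z=[0:\dots:0:1]$. The last $j+1$ homogeneous coordinates define a section $t$ of $(j+1)H$ that vanishes only on $\rp^{k-1}$. This gives a null homotopy of the second factor over the complement of $\rp^{k-1}$.

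Each of these null homotopies gives a null homotopy of the product. On the overlap, their smash product is a homotopy between the two. They therefore glue to a stable section of $S((m+1)H)$ over $S^m\times\rp^{k+j}$, which agrees with $t$ outside $Z$.

This stable section is a map of parametrized spectra over $\rp^{k+j}$,
$$
\sip S^m\longrightarrow\sip S((m+1)H),
$$
commuting with the projections to $\bs$. On the fiber over $z$ it is induced by $b\mapsto b$, so it is an equivalence. Passing to the cofibers of the projections gives a fiberwise equivalence $\bs^{m+1}\simeq\si S^{(m+1)H}$. Adams' theorem completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{fields}, part (1)]
Write $K=K^{2n}$ and $T=TS^n$. Recall that $J(T)=[\iota,\iota]\in\pi_{2n-1}(S^n)$, an element of order at most $2$.

Suppose that $T\cong\xi\oplus\br^k$. Then $[\iota,\iota]=\pm\Sigma^kJ(\xi)$, and $J(\xi)\in\pi_{2n-1-k}(S^{n-k})$ is stably null because $\xi$ is stably trivial. The adjoint of $[\iota,\iota]$ is, up to sign, the composite
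$$
S^{2n-1-k}\xrightarrow{J(\xi)}S^{n-k}\longrightarrow\Omega^kS^n,
$$
so it too is stably null. The attaching maps of $K$ and $S^n\times S^n$ differ by $[\iota_1,\iota_1]+[\iota_2,\iota_2]$. Proposition \ref{change}(1) and theorem \ref{recon} give the required equivalence.

Conversely, suppose that $DK\simeq D(S^n\times S^n)$ as $E_k$ rings. By (\ref{proj}) there is a stable map $x:K\to\bs^n$ with $P_k(x)=0$, whose degrees $(u,v)$ on the two $n$-cells are coprime. The map $S^n\vee S^n\to S^n$ of degrees $(u,v)$ carries the attaching map of $K$ to
$$
(uv+u^2+v^2)[\iota,\iota]=[\iota,\iota].
$$
It therefore extends to a map
$$
g:K\longrightarrow S^n\cup_{[\iota,\iota]}e^{2n}\simeq(S^n)^T
$$
of degree one on the top cell.

Both spaces are stably wedges of spheres, and $g$ is onto in homology, so $\si g$ has a section. Choose a Thom class $U$ of $T$ such that $Ug$ and $x$ agree on the $n$-skeleton. Their difference factors through the top cell of $K$. After changing $U$ on the top cell of $(S^n)^T$, we may thus assume that $x=Ug$. Then $P_k(U)\circ g=0$, and so $P_k(U)=0$. Lemma \ref{adams} with $j=0$ gives $k$ vector fields.
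\end{proof}

\begin{proof}[Proof of theorem \ref{fields}, part (2)]
If $TS^m\cong\xi\oplus\br^{k+1}$, then $\xi$ is stably trivial of rank $m-k-1\geq1$. Proposition \ref{change}(2) and theorem \ref{recon} give the equivalence.

Conversely, suppose that $DV_m\simeq D(S^m\times S^{m-1})$ as $E_k$ rings. Then $H^{m-1}(V_m;\bz)\cong\bz$. By the Gysin sequence $m$ is odd, and a generator restricts to a generator on each fiber of $V_m\to S^m$. By (\ref{proj}) this generator lifts to a stable map $x:\sip V_m\to\bs^{m-1}$ with $P_k(x)=0$.

The map $(1,x):\sip V_m\to\bs\vee\bs^{m-1}$ is a fiberwise equivalence over $S^m$. So there is a stable section of $V_m$ on which $x$ vanishes. On each fiber, the map from points to stable sections is the Freudenthal map $S^{m-1}\to QS^{m-1}$, which is $(2m-3)$-connected. As $m\leq2m-3$, our stable section is homotopic to an actual section $s$, with $s^*x=0$.

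Let $F\subset TS^m$ be the orthogonal complement of $s$. Then $V_m/s(S^m)=(S^m)^F$, and $x$ factors as
$$
\sip V_m\longrightarrow\si(S^m)^F\xrightarrow{\ U\ }\bs^{m-1},
$$
with $U$ a Thom class. The first map has a stable section, because $s$ has a retraction. Hence $P_k(U)=0$. Lemma \ref{adams} with $j=1$ gives $k+1$ vector fields.
\end{proof}

\section{The circle action, odd primes, and a proof of theorem \ref{fakes}}

In this section we write $R_X=\sip\Omega X$. For connected $X$ there is a natural equivalence $THH(R_X)\simeq\sip LX$ compatible with the circle actions \cite[\S IV.3]{NS}. In particular $HH_*(C_*\Omega X)\cong H_*(LX)$.

We also use a theorem of Malm \cite{Malm}. Let $M$ be closed, smooth and oriented, and let $[M]\in H_d(LM)$ be the fundamental class of the constant loops. Then the cap product with $[M]$ is an isomorphism
$$
HH^{-*}(C_*\Omega M)\longrightarrow HH_{*+d}(C_*\Omega M)\cong H_{*+d}(LM),
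$$
and it takes the cup product to the loop product.

\begin{proof}[Proof of part (1)]
An odd sphere has a vector field, and $S^m$ has two when $m\equiv3\pmod 4$. So theorems \ref{fields} and \ref{recon} give the equivalence of $E_2$ rings, and an equivalence $R_M\simeq R_N$. We noted in the introduction that $M\not\simeq N$.

The equivalence $R_M\simeq R_N$ induces an equivariant equivalence $\sip LM\simeq\sip LN$. It also induces isomorphisms of Hochschild homology and cohomology that preserve cup and cap products. By Malm's theorem, the loop products correspond if $[M]$ is sent to $[N]$. The Batalin--Vilkovisky operator and the string bracket are defined from the loop product and the circle action \cite{CS}, so they then correspond as well. It remains to show that $[M]$ is sent to $\pm[N]$. Note that $[M]$ generates a direct summand of $H_d(LM;\bz)$, split off by evaluation.

The homology of $LS^a$ is concentrated in the degrees $i(a-1)$ and $i(a-1)+a$, $i\geq0$, and it is torsion free when $a$ is odd. For $N=S^n\times S^n$ with $n\geq5$, the K\"unneth theorem gives $H_{2n}(LN)=\bz[N]$. This settles the first case.

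For $N=S^m\times S^{m-1}$ with $m\geq11$, it gives
$$
H_{2m-1}(LN)=\bz[N]\oplus H_{2m-1}(LS^m),
$$
where the first summand is the kernel of the projection to $H_{2m-1}(LS^m)$. Proposition \ref{change}(2) provides an equivalence $DV_m\simeq DN$ of augmented rings under $DS^m$. We choose $R_{V_m}\simeq R_N$ to be its Koszul dual, which by lemma \ref{koszul} is an equivalence over $R_{S^m}$. The induced isomorphism $H_*(LV_m)\cong H_*(LN)$ then commutes with the projections to $H_*(LS^m)$. The class $[V_m]$ projects to zero, since its image comes from $H_{2m-1}(S^m)$. It is therefore sent to $\pm[N]$.
\end{proof}

\begin{proof}[Proof of part (2)]
Put $b=4p-5$. The group $\pi_{b+2}(S^3)=\pi_{4p-3}(S^3)$ contains an element $\beta$ of order $p$, namely $\alpha_1\circ\alpha_1$ \cite[Ch.~XIII]{Toda}. Define
$$
X=(S^3\vee S^b)\cup_{[\iota_3,\iota_b]+\iota_3\beta}e^{b+3}.
$$
This is a Poincar\'e complex with the cohomology ring of $S^3\times S^b$.

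The James splitting gives $\si\Omega S^3\simeq\bigvee_{i\geq1}\bs^{2i}$. So the stable class of the adjoint of $\beta$ lies in a sum of even stable stems, of degrees at most $4p-6$. The first $p$-torsion in an even stem occurs in degree $2p(p-1)-2$, which is larger. Hence this class is zero. By proposition \ref{change}(1), $DX\simeq D(S^3\times S^b)$ as $A_\infty$ rings.

In particular $X$ is stably a wedge of spheres, so its Spivak fibration is trivial. There is therefore a degree one normal map to $X$ from a closed framed manifold of dimension $4p-2$. Since $X$ has no homology in the middle dimension, the surgery obstruction is the Kervaire invariant of this framed manifold. It vanishes because $4p$ is not a power of $2$ \cite{Browder}. By simply connected surgery \cite{Browder2}, $X$ is homotopy equivalent to a closed smooth manifold $M$. Theorem \ref{recon} gives $\cl_1(M)\simeq\cl_1(S^3\times S^b)$ as $E_2$ rings.

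Finally, $\pi_{b+2}(X)$ is the quotient of
$$
\pi_{b+2}(S^3)\oplus\pi_{b+2}(S^b)\oplus\bz[\iota_3,\iota_b]
$$
by the subgroup generated by $[\iota_3,\iota_b]+\iota_3\beta$. In this quotient the Whitehead product $[\iota_3,\iota_b]=-\iota_3\beta$ has order $p$. But a product of odd spheres is an $H$-space at $p$, so its Whitehead products vanish $p$-locally. Thus $M$ is not $p$-locally equivalent to $S^3\times S^b$.
\end{proof}

\end{document}
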